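\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\CH}{C^{1+\mathrm H}}
\DeclareMathOperator{\dis}{dis}

\title{Global rigidity and its exceptions near de la Llave examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which smooth Anosov diffeomorphisms of $\T^4$ near a de la Llave example are characterized, up to $C^{1+\text{H\"older}}$ conjugacy, by their eigenvalues at periodic points. The exceptions are exactly those which are $C^{1+\text{H\"older}}$ conjugate to a smooth skew product $(x,y)\mapsto(g(x),By+\varphi(x))$. This proves, in global form, a conjecture recorded by Gogolev and Leguil, and answers their questions on global and on volume-preserving rigidity.
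\end{abstract}

\maketitle

\section{Introduction}

We study the extent to which periodic eigenvalues determine an Anosov diffeomorphism of the four-torus. Diffeomorphisms are $C^\infty$ unless stated otherwise, ``smooth'' means $C^\infty$, and $\CH$ means $C^1$ with H\"older derivative. Let $F$ and $G$ be Anosov and let $h$ be a homeomorphism with $h\circ F=G\circ h$. The conjugacy $h$ is \emph{isospectral} if $DF^n(p)$ and $DG^n(h(p))$ have the same eigenvalues whenever $F^n(p)=p$. Every $C^1$ conjugacy is isospectral.

\begin{definition}
An Anosov diffeomorphism $F$ is \emph{rigid} if every isospectral conjugacy from $F$ to an Anosov diffeomorphism $G$ is a $\CH$ diffeomorphism.
\end{definition}

Here $G$ need not be close to $F$. So rigidity implies both the local rigidity and the deformation rigidity considered in~\cite{GL}.

On $\T^2$ every Anosov diffeomorphism is rigid, by work of de la Llave, Marco and Moriy\'on~\cite{MM,dlL}. For nonlinear diffeomorphisms of $\T^3$ see~\cite{GG,MP}, and for global results on irreducible automorphisms see~\cite{DG,KS2,W}. On $\T^4$ rigidity can fail.

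\subsection{de la Llave examples}
Fix $A,B\in\mathrm{SL}(2,\Z)$ with eigenvalues $\lambda^{\pm1}$ and $\mu^{\pm1}$, where $0<\lambda<\mu<1$, and put $\alpha=\log\mu/\log\lambda\in(0,1)$. De la Llave~\cite{dlL} found that the skew products
$$L_\varphi(x,y)=(Ax,By+\varphi(x)),\qquad (x,y)\in\T^2\times\T^2,$$
with $\varphi$ in a given homotopy class, are isospectral but in general not $C^1$ conjugate. Gogolev~\cite{Go} extended this to the \emph{generalized de la Llave diffeomorphisms}
\begin{equation}\label{model}
(x,y)\mapsto(g(x),By+\varphi(x)),
\end{equation}
where $g$ is a nonlinear Anosov diffeomorphism close to $A$. He also showed that isospectral perturbations of $g\times B$ are $\CH$ conjugate to skew products of this form.

Gogolev and Leguil~\cite{GL} proved that a $C^2$-open and $C^\infty$-dense set of diffeomorphisms near $L_\varphi$ is locally rigid and deformation rigid. Their proof uses dissipation in the center direction. They asked for global rigidity (Q1) and for a volume-preserving version (Q2). They also recorded Gogolev's conjecture that a diffeomorphism near $L_\varphi$ is locally rigid whenever its center foliation is not $C^1$.

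\subsection{Classification of the non-rigid diffeomorphisms}
Let $L$ be the automorphism homotopic to $L_\varphi$. Let $\cN_\eps$ be the set of Anosov diffeomorphisms homotopic to $L$ whose four Lyapunov exponents at every periodic point are within $\eps$ of those of $L$. This set contains a $C^1$ neighborhood $\cU$ of $L_\varphi$. For small $\eps$ each $F\in\cN_\eps$ has a dominated splitting $E^{ss}\oplus E^{ws}\oplus E^{wu}\oplus E^{uu}$, and $E^{ws}\oplus E^{wu}$ is tangent to a \emph{center foliation} $W^c$ by $2$-tori.

\begin{theoalph}\label{main}
There is $\eps>0$ such that the following are equivalent for $F\in\cN_\eps$.
\begin{enumerate}
\item $F$ is not rigid.
\item Any two periodic points on the same center leaf have the same Lyapunov exponents.
\item $F$ is $\CH$ conjugate to a diffeomorphism~\eqref{model} with $g$ a smooth Anosov diffeomorphism and $\varphi$ smooth.
\end{enumerate}
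If they hold, the weak exponents equal $\pm\log\mu$ at all periodic points, and the diffeomorphisms isospectral to $F$ form uncountably many $C^1$ conjugacy classes.
\end{theoalph}

The center foliation of~\eqref{model} is smooth, so the conjecture follows, with a global conclusion.

\begin{coralph}
If $F\in\cN_\eps$ and $W^c$ is not a $C^1$ foliation, then $F$ is rigid.
\end{coralph}

\begin{coralph}\label{generic}
The rigid diffeomorphisms form a $C^1$-open and $C^\infty$-dense subset of $\cU$. The same is true within the volume-preserving diffeomorphisms in $\cU$.
\end{coralph}

Indeed, the failure of (2) is a $C^1$-open condition. It can be arranged by a small volume-preserving perturbation that changes the weak eigenvalues at a fixed point. This answers (Q2). A periodic point whose weak eigenvalues have product different from $1$, as in the construction of~\cite{GL}, also rules out (2). This answers (Q1).

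\begin{remark}
The proof uses derivatives of all orders, and we make no claim in finite regularity. We do not treat question (Q3) of~\cite{GL}, in which only the Jacobians are assumed to match.
\end{remark}

The main implication is (1)$\Rightarrow$(2). Its proof has three steps. An isospectral conjugacy which is not $\CH$ fails to preserve a strong foliation, say $W^{uu}$.
\begin{enumerate}
\item The two strong unstable holonomies differ by a translation of the weak unstable leaves. These leaves are dense in the center tori, and this forces the weak unstable exponent to be constant. Together with its time reversal, this short step already gives generic global rigidity.
\item For one of the two diffeomorphisms, $W^{uu}$ is then not the linear foliation. We show that this forces its center foliation to be $C^\infty$. This is the heart of the paper.
\item Both strong unstable holonomies are almost projective on weak stable leaves. Comparing them shows that the weak stable exponent is constant as well.
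\end{enumerate}
Several ingredients come from earlier work. The function $\psi$ below is the modulus introduced in~\cite{Go}. Relations between weak exponents, strong foliations and the regularity of weak foliations appear in~\cite{GS,KS}, under irreducibility or density assumptions which fail here. The use of polynomial interpolation follows Journ\'e~\cite{Jo}, and the Schwarzian argument follows Ghys~\cite{Gh}. The sums in \S\ref{sec:ws} are the periodic cycle functionals of~\cite{KK}, used for rigidity in~\cite{GRH}. As in~\cite{GL}, we exploit the smoothness of the full Jacobian.

\section{Preparations and structure of the proof}

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the diffeomorphisms and on the number of derivatives, but not on points or on $n$. The symbol $\eps'$ denotes various positive numbers which depend only on $L$ and $\eps$ and tend to $0$ with $\eps$. We impose finitely many smallness conditions on $\eps$. Every statement has a counterpart for $F^{-1}$. We pass to the universal cover without comment.

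\subsection{Standard facts}
Let $F\in\cN_\eps$.

\emph{The splitting.} We use the following theorem of DeWitt and Gogolev~\cite{DG}. Fix a transitive subshift of finite type, a H\"older exponent, and numbers $\chi_1>\dots>\chi_d$. Then a H\"older linear cocycle whose periodic exponents are all close enough to the $\chi_i$ has a dominated splitting into lines. We apply it to $DF$, coded by a Markov partition of $L$. The H\"older exponent is uniform over $\cN_\eps$, because periodic exponents control the contraction rates of $F^{\pm1}$~\cite{Ka}. This gives the H\"older splitting above, as in~\cite[\S2]{GL}.

Let $e^*$ be a unit vector field spanning $E^*$, write $DF\,e^*=J^*\,e^*\circ F$, and let $J^*_n$ be the product of $J^*$ over $n$ iterates. Up to a factor $(Ce^{\eps n})^{\pm1}$, $J_n^*$ is the $n$-th power of the corresponding eigenvalue of $L$.

\emph{Linear coordinates.} By the Franks--Manning theorem, $F$ is conjugate to $L$ by a bi-H\"older homeomorphism homotopic to the identity. We use it to transport to $F$ the following objects:
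\begin{itemize}
\item the projection $\pi\colon\T^4\to\T^2$, with $\pi\circ F=A\circ\pi$;
\item the eigencoordinates $x^s,y^s,y^u,x^u$, which $F$ multiplies by $\lambda,\mu,\mu^{-1},\lambda^{-1}$;
\item the commuting flows $T^{ss}_t,T^{ws}_t,T^{wu}_t,T^{uu}_t$ which add $t$ to one of these coordinates;
\item the \emph{center translations} $R_\zeta$, $\zeta\in\T^2$, along the fibers of $\pi$.
\end{itemize}
A priori these are only continuous. Write $\pi(T^{ss}_\sigma T^{uu}_tz)=\pi z+\sigma\mathbf s+t\mathbf u$.

Comparing growth rates shows that the leaves of $W^{ws}$ and $W^{wu}$ are the orbits of $T^{ws}$ and $T^{wu}$~\cite{GG,GL}. The center leaves are the fibers of $\pi$, and each weak leaf is dense in its fiber. Let $W^{cu}$ and $W^{cs}$ be the foliations by level sets of $x^s$ and of $x^u$. Strong leaves need not be orbits of $T^{ss}$ or $T^{uu}$. By transversality, however, $\pi$ maps them homeomorphically onto stable or unstable lines of $A$. A strong segment whose projection has length at most $\lambda^n$, $n\ge0$, has length $O((\lambda e^\eps)^n)$.

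If $h$ is an isospectral conjugacy from $F$ to $G$, we may change $G$ by a linear conjugacy so that $h$ is homotopic to the identity. Then $G\in\cN_\eps$. We choose the linear coordinates of $G$ so that $h$ is the identity in coordinates. In particular $h$ preserves the weak foliations.

\emph{Regularity.} The leaves of $W^s,W^u,W^{ss},W^{uu}$ are uniformly smooth, and $E^{uu}$ is uniformly smooth along $W^u$. The weak leaves are uniformly $C^r$ for a non-integer $r\geq1/\alpha-\eps'>1$~\cite{HPS}.

Journ\'e's lemma~\cite{Jo} says the following for $r\in(1,\infty]\setminus\Z$: a function which is uniformly $C^r$ along two transverse continuous foliations with uniformly $C^r$ leaves is $C^r$. Applied to graphing functions, it shows that the leaves of $W^{cu}$ are uniformly $C^r$ whenever those of $W^{ws}$ are. The same holds for $W^{cs}$ and $W^{wu}$.

\emph{Affine parameters.} For $*\in\{wu,uu\}$ and $q\in W^u(z)$ put
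$$\rho^*(z,q)=\prod_{n\ge1}\frac{J^*(F^{-n}z)}{J^*(F^{-n}q)}.$$
Integrating $\rho^*(z,\cdot)$ from $z$ along $W^*(z)$ gives the \emph{affine parameter} $a^*_z\colon W^*(z)\to\R$. It is a homeomorphism, depends continuously on $z$, and satisfies $a^*_{Fz}\circ F=J^*(z)a^*_z$. Parameters based at two points of a leaf differ by an affine map. For the stable foliations the density is $\prod_{n\ge0}J^*(F^nq)/J^*(F^nz)$.

\emph{Holonomy.} A translation $T=T^{wu}_{t'}T^{uu}_t$ is $C^1$ along weak stable leaves, with derivative
\begin{equation}\label{hol}
T'(q)=\prod_{n\ge1}\frac{J^{ws}(F^{-n}Tq)}{J^{ws}(F^{-n}q)}.
\end{equation}
To see this, cut the $F^{-n}$-image of a weak stable arc into pieces of length about $\mu^{n/2}$. The map $F^{-n}TF^n$ moves points by $O((\mu e^\eps)^n)$, so it changes the lengths of the pieces by factors tending to $1$. The distortion of $F^n$ on the pieces also tends to $1$.

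\subsection{Matching of foliations}
The next lemma is essentially~\cite[Theorem D]{Go}. We include a proof in the present generality. It applies equally to iterates.

\begin{lemma}\label{affine}
Let $h$ conjugate $F,G\in\cN_\eps$ and let $*\in\{wu,uu\}$. Suppose that $h(W^*_F)=W^*_G$ and that the exponents along $E^*$ agree at corresponding periodic points. Then there is a H\"older function $\gamma$ with
$$J^*_G\circ h=J^*_F\,e^{\gamma\circ F-\gamma},\qquad a^{*}_{G,hz}\circ h=e^{\gamma(z)}a^{*}_{F,z}.$$
Consequently, an isospectral conjugacy which preserves both strong foliations is a $\CH$ diffeomorphism.
\end{lemma}

\begin{proof}
The Livshits theorem gives $\gamma$ up to an additive constant. The increasing maps $h_z=e^{-\gamma(z)}a^*_{G,hz}\circ h\circ(a^*_{F,z})^{-1}$ satisfy $h_{Fz}(J^*(z)t)=J^*(z)h_z(t)$. By compactness and this scaling, $|h_z(t)|\asymp|t|$. So $h$ is bi-Lipschitz along $W^*$, and differentiable almost everywhere on each leaf.

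Let $z$ be a point of differentiability and $c=h_z'(0)>0$. The set $K=\{q:h_q(t)\equiv ct\}$ is closed and is a union of leaves of $W^*$. By scaling, it contains the $\omega$-limit set of $z$.

If $*=wu$, then $K$ is a union of fibers, and we choose $z$ so that $\pi z$ has a dense forward orbit. If $*=uu$, we choose $z$ with a dense forward orbit. This is possible by Fubini's theorem, since $W^{uu}$ is a smooth foliation of each unstable leaf and almost every point of that leaf has a dense forward orbit. In both cases $K=\T^4$, and we absorb $c$ into $\gamma$. The last assertion follows from Journ\'e's lemma.
\end{proof}

\begin{lemma}\label{ufun}
On each leaf $W^u(z)$ there is a function $u_z$, uniformly smooth on bounded sets and continuous in $z$, with
$$u_z(z)=0,\qquad du_z(e^{uu})=0,\qquad du_z(e^{wu}(q))=\rho^{wu}(z,q).$$
Its level sets are the strong unstable leaves.
\end{lemma}

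\begin{proof}
Let $\vartheta$ be a unit covector field on $E^u$ annihilating $E^{uu}$. It is smooth along $W^u$. Normalize the forms $(F^{-n})^*\vartheta$ on $W^u(z)$ to equal $1$ on $e^{wu}(z)$. They converge locally in $C^\infty$ to a form with the required values. Their exterior derivatives are $O(\mu^{-n}\cdot\lambda^n\mu^ne^{3\eps n})$, so the limit is closed.
\end{proof}

\subsection{Three propositions}
We say that the weak unstable exponent is \emph{constant} if it equals $-\log\mu$ at every periodic point. We use the same word for the weak stable exponent and $\log\mu$.

\begin{proposition}\label{P1}
\textup{(a)} Let $h$ be an isospectral conjugacy between $F,G\in\cN_\eps$. If $h(W^{uu}_F)\ne W^{uu}_G$, then the weak unstable exponent is constant.

\textup{(b)} Suppose that $F\in\cN_\eps$ has constant weak unstable exponent. Then there is a continuous function $\psi=\psi_F\colon\T^2\times\R\to\R$ such that
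$$W^{uu}(z)=\{T^{wu}_{\psi(\pi z,t)}T^{uu}_tz:\ t\in\R\}.$$
Moreover, the function
$$U_z=y^u-y^u(z)-\psi(\pi z,x^u-x^u(z))$$
on $\R^4$ restricts on $W^u(z)$ to $e^{\gamma(z)}u_z$, with $\gamma$ continuous on $\T^4$.
\end{proposition}

\begin{proposition}\label{P2}
Suppose that $F\in\cN_\eps$ has constant weak unstable exponent and $\psi_F\not\equiv0$. Then $\pi$ is a smooth submersion for a suitable smooth structure on the base. If the weak stable exponent is also constant, the action of $\T^2$ by center translations is smooth.
\end{proposition}

In this situation $F$ factors onto a smooth Anosov diffeomorphism $g$ of the base. The strong exponents of $F$ at a periodic point $p$ are the exponents of $g$ at $\pi p$.

\begin{proposition}\label{P3}
Under the assumptions of Proposition~\textup{\ref{P1}(a)}, the weak stable exponent is constant too.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main} assuming Propositions~\ref{P1}--\ref{P3}]
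(1)$\Rightarrow$(2). Let $h$ be an isospectral conjugacy from $F$ to $G$ which is not a $\CH$ diffeomorphism. By Lemma~\ref{affine}, after reversing time if necessary, $h(W_F^{uu})\ne W_G^{uu}$. By Propositions~\ref{P1} and~\ref{P3} both weak exponents are constant. Since $\psi_F\neq\psi_G$, Proposition~\ref{P2} applies to $F$ or to $G$. So the strong exponents depend only on the center leaf.

(2)$\Rightarrow$(3). Consider a fiber of period $k$, and let $\chi$ be the common weak unstable exponent of its periodic points. By the Livshits theorem on this fiber, weak unstable arcs in it grow like $e^{nk\chi}$ under $F^{nk}$. In linear coordinates they grow like $\mu^{-nk}$. Hence the weak unstable exponent is constant, and likewise the weak stable one.

It suffices to find a smooth structure on $\T^4$, $\CH$ compatible with the given one, in which $F$ and the action $R$ are smooth. Indeed, $\pi$ is then a smooth principal $\T^2$-bundle over a torus. It is topologically trivial, hence smoothly trivial. Since $F\circ R_\zeta=R_{B\zeta}\circ F$, the map $F$ takes the form~\eqref{model} in a trivialization.

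If $\psi_F$ or $\psi_{F^{-1}}$ is nonzero, the given structure works by Proposition~\ref{P2}. Otherwise the strong leaves are the orbits of $T^{ss}$ and $T^{uu}$. The plane $\{y^s=y^u=0\}$ is rational, so it projects to an invariant $2$-torus $S$. This torus is subfoliated by strong leaves, so it is smooth by Journ\'e's lemma.

Let $\Gamma$ be the finite group of center translations preserving $S$. Each of its elements commutes with an iterate of $F$, preserves the strong foliations, and is isospectral by (2). By Lemma~\ref{affine} it is affine on strong leaves, and hence smooth on $S$. The map $(z,\zeta)\mapsto R_\zeta z$ identifies the smooth manifold $(S\times\T^2)/\Gamma$ with $\T^4$. It identifies the quotient of $F|_S\times B$ with $F$. This conjugacy is isospectral by (2) and preserves the strong foliations, so it is $\CH$ by Lemma~\ref{affine}. This gives the required structure.

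(3)$\Rightarrow$(1). This is de la Llave's construction, as extended in~\cite{Go}. Let $F_0$ be the model~\eqref{model}; the exponents of $g$ are the strong ones. Let $Be=\mu^{-1}e$ with $e\neq0$. Choose a fixed point $x_0$ of $g$ and a point $x_1\neq x_0$ homoclinic to it. Choose a smooth function $\theta$ with $\theta(x_1)=1$ which vanishes on the rest of the orbit closure of $x_1$.

Define $F_t$ by replacing $\varphi$ with $\varphi_t=\varphi+t\theta e$. The map
$$h_t(x,y)=\Big(x,\ y-t\sum_{n\ge0}\mu^{n+1}\theta(g^nx)\,e\Big)$$
is an isospectral conjugacy from $F_0$ to $F_t$. The strong unstable leaf of $F_t$ through $(x,y)$ is the graph over $W^u_g(x)$ of
$$x'\mapsto y+\sum_{n\ge1}B^{n-1}\big(\varphi_t(g^{-n}x')-\varphi_t(g^{-n}x)\big).$$
Put $\mathcal F_t=h_t^{-1}(W^{uu}_{F_t})$. Over $x_1$, the leaves of $\mathcal F_t$ and $\mathcal F_0$ through $(x_0,y)$ differ by
$$t\sum_{n\in\Z}\mu^{n+1}\big(\theta(g^nx_1)-\theta(x_0)\big)e=t\mu e.$$
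So the foliations $\mathcal F_t$ are pairwise distinct.

A $C^1$ conjugacy from $F_t$ to $F_{t'}$ preserves strong foliations. It therefore yields a homeomorphism which commutes with $F_0$ and maps $\mathcal F_t$ to $\mathcal F_{t'}$. Homeomorphisms commuting with $F_0$ are affine in linear coordinates, and there are only countably many of them. Hence each $C^1$ conjugacy class contains only countably many $F_t$. This proves (1) and the last assertion of the theorem.
\end{proof}

\section{The Proof}

\subsection{Mismatch of strong foliations forces a constant weak exponent}
\begin{proof}[Proof of Proposition~\ref{P1}]
Let $h$ conjugate $F,G\in\cN_\eps$, and assume for now only that the weak unstable exponents agree. Take $\gamma$ from Lemma~\ref{affine} with $*=wu$. Then
$$\rho^{wu}_G(hz,hq)=e^{\gamma(z)-\gamma(q)}\rho_F^{wu}(z,q),$$
and $h$ has derivative $e^{\gamma(q)}$ along $W^{wu}$ at $q$. So the function
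$$u_{G,hz}\circ h-e^{\gamma(z)}u_{F,z}$$
has zero derivative along every weak unstable leaf in $W^u(z)$. Let $\omega(z,t)$ be its value on the weak leaf through $T^{uu}_tz$. The function $\omega$ is continuous. Changing the base point in Lemma~\ref{ufun} gives
\begin{equation}\label{omega}
\omega(z,t)=\rho_G^{wu}(hz,hz')\,\omega(z',t)\qquad\text{for } z'\in W^{wu}(z).
\end{equation}

(a) Let $p$ have period $k$. If $\omega(p,\cdot)\equiv0$, then $h$ preserves the strong leaves in the dense set $W^u(p)$, and hence everywhere. So $\omega(p,t)\ne0$ for some $t$.

By~\eqref{omega}, the zero set of $\omega(\cdot,t)$ in the fiber of $p$ is a closed union of weak leaves. It is therefore empty. By compactness of the fiber and~\eqref{omega} again, $\rho_G^{wu}(hp,\cdot)$ is bounded away from $0$ and $\infty$ on the whole leaf $W^{wu}_G(hp)$.

Thus the affine parameter on this leaf is comparable to arclength. At large scales it is then comparable to $y^u-y^u(p)$. The map $G^k$ multiplies the former by $J^{wu}_{G,k}(hp)$ and the latter by $\mu^{-k}$. These two numbers must be equal.

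(b) Take $G=L$. Then $\rho_G^{wu}\equiv1$, and $u_{G,hz}\circ h=y^u-y^u(z)$ if $y^u$ is suitably scaled. By~\eqref{omega} and density, $\omega(z,t)$ depends only on $(\pi z,t)$. Put $\psi(\pi z,t)=\omega(z,t)$. Then $U_z=e^{\gamma(z)}u_z$ on $W^u(z)$, and the zero set of this function is $W^{uu}(z)$.
\end{proof}

In case (b), center translations preserve $W^{uu}$, and
\begin{equation}\label{psi}
\psi(x,t+t')=\psi(x,t)+\psi(x+t\mathbf u,t'),\qquad\psi(Ax,t/\lambda)=\psi(x,t)/\mu .
\end{equation}
In particular $|\psi(x,t)|\lesssim|t|^\alpha$. The function $U_z$ is constant on stable leaves, and $U_{z'}=U_z$ for $z'\in W^{ws}(z)$. For $z'=T^{ss}_\sigma z$ we have
\begin{equation}\label{Delta}
U_{z'}-U_z=\Delta(\pi z,\sigma,x^u-x^u(z)),\qquad\Delta(x,\sigma,t):=\psi(x,t)-\psi(x+\sigma\mathbf s,t).
\end{equation}
If $\Delta\equiv0$, then $\psi(x,t)$ is independent of $x$, because stable lines are dense. It is then linear in $t$, and so vanishes by~\eqref{psi}. Thus $\psi\not\equiv0$ implies $\Delta\not\equiv0$.

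\subsection{Two criteria for smoothness}
Consider smooth functions or fields $f$ on balls in unstable leaves, indexed by a sequence $\eta\to0$. Call them \emph{tame} if $\|f\|_{C^k}\le\eta^{-o(1)}$ for every $k$. Sums and products of tame functions are tame. So are quotients by tame functions which are bounded away from zero.

On balls of fixed radius we have the interpolation inequality $\|f\|_{C^k}\lesssim\|f\|_{C^0}^{1-k/j}\|f\|_{C^j}^{k/j}$. Taking $j$ large gives, for any fixed $K$:
\begin{equation}\label{tame}
\text{if $f$ is tame, $|f|\lesssim m$ and $m\gtrsim\eta^K$, then $f/m$ is tame.}
\end{equation}

\begin{lemma}\label{crit}
Let $E$ be $E^{wu}$ or $E^s$, and let $c>0$. Suppose that, along a sequence $\eta\to0$, there are unstable balls of radius $\eta^{o(1)}$ carrying tame fields within angle $O(\eta^c)$ of $E$. These are fields of lines tangent to the leaf if $E=E^{wu}$, and fields of planes if $E=E^s$. Then $E$ is uniformly smooth along $W^u$.
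\end{lemma}

\begin{proof}
Write lines in $E^u$ transverse to $E^{uu}$ as graphs over the orthogonal complement of $E^{uu}$. Write planes transverse to $E^u$ as graphs over $(E^u)^\perp$. Our fields become sections $\xi$ of a vector bundle which is uniformly smooth along $W^u$. The derivative $DF$ acts on them by an affine operator
$$\mathcal T\xi=(M\xi+\xi_0)\circ F^{-1},$$
with $M$ and $\xi_0$ uniformly smooth along $W^u$. The bundle $E$ is a continuous fixed section. Let $K>1$ bound $\|M\|$.

Fix $k$ with $K(\mu e^\eps)^k<1$. The coefficient of the $k$-th derivative of $\xi$ in the $k$-th derivative of $\mathcal T^l\xi$ is $O(K^l(\mu e^\eps)^{kl})$. Take $l$ large and interpolate the lower order terms. For unstable balls $B(q)$ of a fixed small radius we get
\begin{equation}\label{LY}
\|\mathcal T^l\xi\|_{C^k(B(F^lq))}\le\tfrac12\|\xi\|_{C^k(B(q))}+C\big(1+\|\xi\|_{C^0(B(q))}\big).
\end{equation}

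After $o(|\log\eta|)$ iterates, the given fields are defined on balls of unit radius. They still have $C^k$ norm $\eta^{-o(1)}$, and they are within $\eta^{c-o(1)}$ of $E$. Apply $\mathcal T^l$ a further $j=\lfloor c'|\log\eta|\rfloor$ times, with $c'>0$ so small that $K^{lj}\le\eta^{-c/2}$. The distance to $E$ remains $o(1)$ throughout. By~\eqref{LY}, the final $C^k$ norms on the balls $B(q)$ are at most $2^{-j}\eta^{-o(1)}+O(1)=O(1)$.

The centers $q$ of these balls fill unstable discs of growing radius, so they become dense in $\T^4$. In the limit, $E$ is uniformly $C^{k-1}$ along every unstable leaf. Since $k$ can be taken arbitrarily large, the lemma follows.
\end{proof}

\begin{lemma}\label{parallel}
Suppose that the weak unstable leaves of $F\in\cN_\eps$ are uniformly smooth. Let $v_z$ be the function of $x^u$ which equals $a_z^{uu}$ on $W^{uu}(z)$. Then $(u_z,v_z)$ is a uniformly smooth chart on bounded subsets of $W^u(z)$. Moreover, $v_{z'}$ is an affine function of $v_z$ for every $z'\in W^{cu}(z)$.
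\end{lemma}

\begin{proof}
The density $\rho^{uu}(z,\cdot)$ is smooth on $W^u(z)$, and we use it to measure lengths of strong segments. For $|t|\le1$, let $d_{z,t}(u)$ be the signed length of the segment of $\{u_z=u\}$ between $W^{wu}(z)$ and $W^{wu}(T^{uu}_tz)$. These functions are uniformly smooth on $[-1,1]$. With $z_n=F^{-n}z$, invariance gives
$$d_{z,t}'(0)=\frac{J_n^{uu}(z_n)}{J_n^{wu}(z_n)}\,d'_{z_n,\lambda^nt}(0).$$
On $[-1,1]$ we have $|d_{z_n,\lambda^nt}|\lesssim(\lambda e^\eps)^n$. By interpolation, the derivative of this function is $O(\lambda^{n(1-\eps')})$. Hence $|d'_{z,t}(0)|\lesssim\mu^n\lambda^{-n\eps'}\to0$.

Moving $z$ along its weak leaf shows that $d_{z,t}$ is constant. Adding up segments gives the same for all $t$. Therefore $v_z(q)$ is the signed length of the strong segment from $W^{wu}(z)$ to $q$. This is a smooth function of $q$, and it is an affine parameter on every strong leaf in $W^u(z)$.

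This proves the first claim, and the second for $z'\in W^u(z)$. The second claim extends to all $z'$ in the fiber of $z$, by continuity and the density of $W^{wu}(z)$ in that fiber. It then follows for all $z'\in W^{cu}(z)$.
\end{proof}

In \S\S\ref{sec:wu}--\ref{sec:center} we assume that $F$ has constant weak unstable exponent and that $\psi\not\equiv0$. Near a point $z\in\R^4$ we use ordinary affine coordinates $(w,s,b)\in\R\times\R\times\R^2$, centered at $z$, with axes $E^{ss}(z)$, $E^{ws}(z)$, $E^u(z)$. We fix a small disc $\D$ around the origin of the $b$-plane. Unstable leaves passing close to $z$ are locally graphs over $\D$, and we regard functions on them as functions on $\D$.

\subsection{Smoothness of the weak unstable foliation}\label{sec:wu}
The idea is that the function~\eqref{Delta} is constant on weak unstable leaves, and can be approximated by a smooth function with an error much smaller than its size.

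\begin{lemma}\label{wu}
The bundle $E^{wu}$ is uniformly smooth along $W^u$.
\end{lemma}

\begin{proof}
\emph{A lower bound.} Choose $t_0>0$ such that $x^u-x^u(z)$ takes all values in $[-t_0,t_0]$ on each of the graphs over $\D$ just described. By additivity, $\Delta(x,\sigma,t)\neq0$ for some $x$, some $|\sigma|\le1$ and some $|t|\le t_0$. By~\eqref{psi},
$$\Delta(A^nx,\lambda^n\sigma,\lambda^{-n}t)=\mu^{-n}\Delta(x,\sigma,t).$$
Cut the interval of length $\lambda^{-n}|t|$ into $O(\lambda^{-n})$ pieces of length at most $t_0$. One of them contributes at least a constant times $(\lambda/\mu)^n$. So for every large $n$ there are points $z$ and $z'=T^{ss}_{\lambda^n\sigma}z$ with
\begin{equation}\label{lower}
\sup_{b\in\D}|(U_{z'}-U_z)(q(b))|\gtrsim(\lambda/\mu)^n .
\end{equation}
Here $q(b)=(w'(b),s'(b),b)$ parametrizes $W^u(z')$ in the chart at $z$.

\emph{A smooth approximation.} Put $\eta=(\mu e^\eps)^n$. The leaves of $W^{cu}$ are uniformly $C^r$ with $r\ge1/\alpha-\eps'$, and $W^{cu}(z)$ is locally a graph over the $(s,b)$-space. Let $\Upsilon(s,b)$ be the restriction of $U_z$ to this graph. It is constant on weak stable leaves and uniformly smooth on unstable leaves. By Journ\'e's lemma it is uniformly $C^r$.

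Let $N=\lceil r\rceil$, and choose $z_0,\dots,z_N\in W^{ws}(z)$ with $s(z_i)=i\eta$. Let $s_i(b)$ be the $s$-coordinate on $W^u(z_i)$. The functions $s_i$, $s'$ and $\Upsilon_i(b)=\Upsilon(s_i(b),b)$ are uniformly smooth.

By~\eqref{hol} and transversality, $|s_i-s_j|\asymp\eta$ on $\D$ for $i\ne j$. Also $|s'-s_0|\lesssim\eta$, because $T^{ss}_{\lambda^n\sigma}=F^nT^{ss}_\sigma F^{-n}$ moves points by $O(\eta)$. By~\eqref{tame}, the functions $(s_i-s_j)/\eta$ and $(s'-s_j)/\eta$ are tame. Hence so is the Lagrange interpolant
$$\widetilde U(b)=\sum_{i=0}^N\Upsilon_i(b)\prod_{j\ne i}\frac{s'(b)-s_j(b)}{s_i(b)-s_j(b)} .$$
It satisfies $\widetilde U(b)=\Upsilon(s'(b),b)+O(\eta^r)$.

The point $q(b)$ is joined to $W^{cu}(z)$ by a strong stable segment of length $O((\lambda e^\eps)^n)$, and $U_z$ is constant on that segment. Since $\Upsilon$ is Lipschitz,
$$U_z(q(b))=\Upsilon(s'(b),b)+O((\lambda e^\eps)^n).$$
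Thus the tame function $f=U_{z'}\circ q-\widetilde U$ satisfies
\begin{equation}\label{approx}
f=(U_{z'}-U_z)\circ q+O(\lambda^{n(1-\eps')}).
\end{equation}

\emph{Conclusion.} Let $m=\sup_\D|f|$. By~\eqref{lower} and~\eqref{approx}, $m\gtrsim(\lambda/\mu)^n$, and the error in~\eqref{approx} is $O(m\eta^{1/2})$. By~\eqref{tame}, $f/m$ is tame. It has supremum norm $1$ and is $o(1)$ at $z'$. So $|d(f/m)|\gtrsim1$ at some point of $\D$, and hence on a ball of radius $\eta^{o(1)}$ in $\D$.

By~\eqref{Delta} and~\eqref{approx}, $f/m$ is constant up to $O(\eta^{1/2})$ on weak unstable arcs. These arcs are uniformly $\CH$. Considering arcs of length $\eta^{1/4}$, we find that the derivative of $f/m$ along $e^{wu}$ is $O(\eta^c)$ for some $c>0$. So on a ball of radius $\eta^{o(1)}$, the kernel of $df$ is a tame line field within $O(\eta^c)$ of $E^{wu}$. Lemma~\ref{crit} completes the proof.
\end{proof}

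By Lemma~\ref{parallel}, the pairs $(U_z,v_z)$ are uniformly smooth charts on unstable leaves. In these charts $F$ is the map $(u,v)\mapsto(u/\mu,J^{uu}(z)v)$, and a center translation is a map $(u,v)\mapsto(u,\kappa v)$. In particular,
\begin{equation}\label{Rsmooth}
\text{center translations are uniformly smooth along $W^u$.}
\end{equation}

\subsection{Smoothness of the weak stable leaves}
We show that $E^s$ cannot be smooth along $W^u$. We then show that it would be, if the weak stable leaves were not smooth.

\begin{lemma}\label{notsmooth}
The bundle $E^s$ is not uniformly smooth along $W^u$.
\end{lemma}

\begin{proof}
Suppose that it is. By Journ\'e's lemma, $W^s$ is a smooth foliation. In our charts, the stable holonomy $T^{ss}_\sigma\colon W^u(z)\to W^u(T^{ss}_\sigma z)$ has the form
$$(u,v)\mapsto(u+\delta(v),H(v)),\qquad H(0)=\delta(0)=0.$$
Here $\delta(v)=\Delta(\pi z,\sigma,t)$ if $v$ is the value of $v_z$ at $T^{uu}_tz$.

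For $|\sigma|\le1$ the functions $H$ and $\delta$ are uniformly smooth near $0$, and $H'(0)\asymp1$. Let $\mathcal S$ denote the Schwarzian derivative. For $|\sigma|\le\lambda^n$, conjugation by $F^n$ gives
$$|\mathcal SH(0)|\lesssim(\lambda e^\eps)^{2n},\qquad|\delta''(0)|\lesssim\mu^{-n}(\lambda e^\eps)^{2n}.$$

A holonomy with $|\sigma|\le1$ is a composition of $O(\lambda^{-n})$ such holonomies, and the partial compositions have bounded derivative at $0$. By the chain rule for $\mathcal S$, $|\mathcal SH(0)|\lesssim\lambda^{n}e^{2\eps n}\to0$. Moving $z$ along $W^u$ changes the charts affinely, so $\mathcal SH\equiv0$. Thus $H$ is a M\"obius homeomorphism of $\R$, and so it is linear.

The same subdivision now gives $|\delta''(0)|\lesssim(\lambda/\mu)^ne^{2\eps n}\to0$. So $\delta$ is linear too. But as $t\to\infty$ we have $|\delta|\lesssim t^\alpha$ and $|v|\gtrsim t^{1-\eps'}$. Hence $\delta\equiv0$. Then $\Delta\equiv0$, a contradiction.
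\end{proof}

\begin{lemma}\label{ws}
The weak stable leaves are uniformly smooth.
\end{lemma}

\begin{proof}
Suppose that they are uniformly $C^r$, with $r>1$ and $2r\notin\Z$. We show that they are uniformly $C^{r+1/2}$. The lemma then follows by induction.

Fix an integer $N>r+1$. In the chart at $z$, parametrize $W^{ws}(z)$ by $s$. By Marchaud's inequality~\cite[Ch.~2]{DL}, it suffices to show that the $N$-th finite differences of this curve with step $\eta$ are $O(\eta^{r+1/2})$, uniformly in $z$ and near $s=0$.

Suppose not. Along a sequence $\eta\to0$ we then find points $z$, and nearby points $z_i=T^{ws}_{t_i}z_0\in W^{ws}(z)$ for $0\le i\le N$, with $s(z_i)=s(z_0)+i\eta$, whose finite difference has norm at least $\eta^{r+1/2}$. For $q$ in the graph of $W^u(z_0)$ over $\D$, put $q_i=T^{ws}_{t_i}q$ and $s_i=s(q_i)$. Define vectors in $\R^4$ by
$$X(q)=\eta^N\sum_{i=0}^N\frac{q_i}{\prod_{j\ne i}(s_i-s_j)},\qquad Y(q)=\frac{q_1-q}{\eta}.$$

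By~\eqref{Rsmooth}, the points $q_i$ are uniformly smooth functions of $q$. By~\eqref{hol}, $|s_i-s_j|\asymp\eta$ for $i\neq j$. So $X$ and $Y$ are tame, by~\eqref{tame}. The vector $N!\,X(z_0)$ is our finite difference. Hence $m=\sup|X|\gtrsim\eta^{r+1/2}$, the field $X/m$ is tame, and $|X|\ge m/2$ on a ball of radius $\eta^{o(1)}$.

We claim that $X(q)$ is within $O(\eta^{r+1})$ of $E^s(q)$. The leaf $W^s(q)$ is a uniformly smooth graph $b=\Sigma(w,s)$. Inside it, $W^{ws}(q)$ is a curve $w=P(s)+Q(s)$. Here $P$ is the Taylor polynomial at $s_0$, and $Q=O(\eta^r)$ for $|s-s_0|\lesssim\eta$. On that interval,
$$\Sigma(P(s)+Q(s),s)=\Sigma(P(s),s)+\partial_w\Sigma(q)\,Q(s)+O(\eta^{r+1}).$$
The linear combination defining $X$ has bounded coefficients and annihilates polynomials in $s$ of degree less than $N$. On the smooth function $\Sigma(P(s),s)$ it is $O(\eta^N)$. So the components of $X$ satisfy
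$$X^s=0,\qquad X^b=\partial_w\Sigma(q)\,X^w+O(\eta^{r+1}),$$
which proves the claim.

On our ball, $X/m$ therefore has norm at least $1/2$, has zero $s$-component, and is within $O(\eta^{1/2})$ of $E^s$. The chord $Y$ has $s$-component of size $\asymp1$, and is within $O(\eta^c)$ of $E^{ws}$ for some $c>0$. Together they span a tame plane field which approximates $E^s$ as required in Lemma~\ref{crit}. This contradicts Lemma~\ref{notsmooth}.
\end{proof}

\subsection{Smoothness of the center foliation}\label{sec:center}
\begin{proof}[Proof of Proposition~\ref{P2}]
By Lemmas~\ref{wu} and~\ref{ws}, all weak leaves are uniformly smooth. Hence so are the leaves of $W^{cu}$ and $W^{cs}$, and Lemma~\ref{parallel} applies to both $F$ and $F^{-1}$. The function $v_z$ is smooth on the unstable leaves in $W^{cu}(z)$ and constant on the weak stable ones. By Journ\'e's lemma it is uniformly smooth on $W^{cu}(z)$.

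Let $\Sigma$ be a small smooth disc transverse to $W^c$, and let $\Pi$ be the local projection onto $\Sigma$ along center leaves. It maps a piece of $W^u(z)$ into the smooth curve $\Sigma\cap W^{cu}(z)$. On that curve $v_z$ is a smooth coordinate, and $v_z\circ\Pi=v_z$. So $\Pi$ is uniformly smooth along $W^u$, with nonzero derivative along $e^{uu}$.

The same holds along $W^s$, with $e^{ss}$. By Journ\'e's lemma $\Pi$ is smooth. It is a submersion, since the images of $e^{uu}$ and $e^{ss}$ are tangent to transverse curves. So $W^c$ is a smooth foliation, and the first assertion follows.

If the weak stable exponent is also constant, the argument for~\eqref{Rsmooth} applies to $F^{-1}$. By Journ\'e's lemma each $R_\zeta$ is then a smooth diffeomorphism. A continuous action of a Lie group by smooth diffeomorphisms is smooth~\cite[Ch.~V]{MZ}.
\end{proof}

\subsection{The weak stable exponent}\label{sec:ws}
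We measure cross-ratios on weak stable leaves in the affine parameter. Let $T$ be a translation as in~\eqref{hol} and let $x\in\T^2$. Define $\dis(T,x)$ as the supremum of
$$\big|\log\big([Tq_1,Tq_2,Tq_3,Tq_4]/[q_1,q_2,q_3,q_4]\big)\big|$$
over all $z\in\pi^{-1}(x)$ and all distinct points $q_1,\dots,q_4\in\{T^{ws}_sz:|s|\le1\}$. Translations carry such arcs to such arcs. So the distortion is subadditive under composition and is unchanged by inversion, with the base point moved accordingly.

\begin{lemma}\label{mob}
Suppose that $F\in\cN_\eps$ has constant weak unstable exponent, and that $\log(J^{ss}J^{uu})$ is cohomologous to a H\"older function of $\pi z$. Then there is $c>0$ such that
$$\dis\big(T^{wu}_{\psi(x,t)}T^{uu}_t,x\big)\lesssim\mu^{n(1+c)}\qquad\text{for } x\in\T^2,\ |t|\le\lambda^n,\ n\geq0.$$
\end{lemma}

\begin{proof}
Put $\beta=\frac12\min(1,1/\alpha-1)$, so that $\max(\lambda,\mu^2)=\mu^{1+2\beta}$. The weak leaves are uniformly $C^{1+\beta}$.

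\emph{The variation of $E^{ws}$.} Let $q'\in W^{uu}(q)$ with $|x^u(q')-x^u(q)|\le\lambda^m$, $m\ge0$. We claim that
\begin{equation}\label{modulus}
d(q,q')+|e^{ws}(q)-e^{ws}(q')|\lesssim\mu^{m(1+\beta)}.
\end{equation}
For $*\ne ws$, let $c_j^*$ be the $e^*$-component of $e^{ws}(F^jq')$ in the frame at $F^jq$. These numbers are bounded. Since $DF$ is Lipschitz,
$$J^*(F^jq)\,c^*_j=J^{ws}(F^jq')\,c^*_{j+1}+O(d_j),\qquad d_j=\min\big(1,(\lambda e^\eps)^{m-j}\big).$$
For $*=wu,uu$, forward iteration gives $|c_0^*|\lesssim\sum_{j\ge0}(\mu e^\eps)^{2j}d_j$. For $*=ss$, backward iteration gives $|c_0^{ss}|\lesssim\sum_{j\ge1}(\lambda e^{2\eps}/\mu)^jd_{-j}$. Both sums are $O(\max(\lambda,\mu^2)^{m(1-\eps')})$, which proves~\eqref{modulus}.

\emph{The derivative of the holonomy.} Let $T$ be the translation in the statement. Take $z\in\pi^{-1}(x)$ and $y=T^{ws}_sz$ with $|s|\le1$, and put $z'=Tz$, $y'=Ty$. Let $a=a^{ws}_z(y)$ and $H(a)=a^{ws}_{z'}(y')$. By~\eqref{hol}, $H'(0)\asymp1$ and
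$$\log\frac{H'(a)}{H'(0)}=\sum_{k\in\Z}\Omega_k,\qquad\Omega_k=\Phi(F^ky')-\Phi(F^kz')-\Phi(F^ky)+\Phi(F^kz),$$
with $\Phi=\log J^{ws}$. The sum does not change if we add to $\Phi$ a constant, a coboundary, or a function of $\pi z$. By our assumptions we may therefore take $\Phi=\log|\det DF|$, which is smooth.

The translation $F^kTF^{-k}$ moves each point of the fiber over $A^kx$ along its strong unstable leaf, and changes $x^u$ by at most $\lambda^{n-k}$. Let $k\le n$. By~\eqref{hol} and~\eqref{modulus}, its derivative along $W^{ws}$ on that fiber is $1+O(\mu^{(n-k)(1+\beta)})$. We obtain
\begin{equation}\label{early}
|\Omega_k|\lesssim\mu^{(n-k)(1+\beta)}\quad(k\le0),\qquad|\Omega_k|\lesssim\mu^{k(1-\eps')}\mu^{(n-k)(1+\beta)}\quad(0\le k\le n).
\end{equation}
The first bound holds because $\Phi$ is Lipschitz. For the second, integrate $d\Phi(e^{ws})$ along the arc from $F^kz$ to $F^ky$ and along its translate, and compare the integrands using~\eqref{modulus}.

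Next, $\Phi$ is uniformly $C^{1+\beta}$ in the affine parameters, and $F^k$ is linear in them. So for $k\ge0$,
\begin{equation}\label{late}
\Omega_k=\kappa_k'H(a)-\kappa_ka+O\big(\mu^{k(1+\beta-\eps')}\big),\qquad|\kappa_k|,|\kappa_k'|\lesssim\mu^{k(1-\eps')},
\end{equation}
where $\kappa_k$ and $\kappa_k'$ do not depend on $a$.

Using~\eqref{early} for $k\le n$ and~\eqref{late} for $k>n$, we get $\sum_k\Omega_k=O(\mu^{n(1-\eps')})$. Hence
$$H(a)=H'(0)a+O(\mu^{n(1-\eps')}).$$
Substitute this into~\eqref{late}. Now use~\eqref{early} for $k\le(1-\beta/4)n$ and~\eqref{late} for larger $k$. With $c=\beta^2/8$, this gives
$$\log H'(a)=\log H'(0)+\kappa a+O(\mu^{n(1+c)}),\qquad|\kappa|\lesssim\mu^{3n/4}.$$
Since $\kappa^2=O(\mu^{n(1+c)})$, it follows that
$$\log\frac{H(a_1)-H(a_2)}{a_1-a_2}=\log H'(0)+\kappa\,\frac{a_1+a_2}2+O(\mu^{n(1+c)}).$$
The first two terms on the right cancel in a cross-ratio.
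\end{proof}

\begin{proof}[Proof of Proposition~\ref{P3}]
By Proposition~\ref{P1}, the weak unstable exponent is constant and $\psi_F\ne\psi_G$. Proposition~\ref{P2} applies to one of $F,G$. By isospectrality and the Livshits theorem, both of them then satisfy the assumptions of Lemma~\ref{mob}. By Lemma~\ref{affine} applied to the inverses, $h$ is affine on weak stable leaves. So $F$ and $G$ define the same cross-ratios.

Choose $x$ and $|t|\le1$ with $\ell=\psi_G(x,t)-\psi_F(x,t)\ne0$. By continuity we may assume that the points $x_n=A^{-n}(x+t\mathbf u)$, $n\ge0$, are dense in $\T^2$. Apply Lemma~\ref{mob} to $F$ and to $G$ at $(A^{-n}x,\lambda^nt)$. By~\eqref{psi}, the two translations differ by $T^{wu}_{\mu^n\ell}$. Hence
$$\dis(T^{wu}_{\mu^n\ell},x_n)\lesssim\mu^{n(1+c)}.$$

Fix $x'\in\T^2$ and $\tau\in\R$. Choose a subsequence with $x_n\to x'$, and integers $k_n=O(\mu^{-n})$ with $k_n\mu^n\ell\to\tau$. The flow $T^{wu}$ preserves fibers, so subadditivity gives
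$$\dis(T^{wu}_{k_n\mu^n\ell},x_n)\lesssim\mu^{nc}\to0.$$
Affine parameters depend continuously on the point, so $\dis(T^{wu}_\tau,x')=0$. Thus, between weak stable leaves, $T^{wu}_\tau$ is a M\"obius homeomorphism of $\R$. That is, it is affine.

The maps $T^{wu}_\tau$ are dense among center translations. Hence the flow $T^{ws}$ acts on each weak stable leaf by affine maps. These maps have no fixed points at nonzero times, so they are translations of the affine parameter. Therefore $y^s$ is itself an affine parameter on each weak stable leaf.

At a point $p$ of period $k$, the map $F^k$ multiplies $y^s-y^s(p)$ by $\mu^k$ and multiplies $a^{ws}_p$ by $J^{ws}_k(p)$. We conclude that $J^{ws}_k(p)=\mu^k$.
\end{proof}

\end{document}
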